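\documentclass[11pt, a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Map}{Map}
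\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{The homology of the braided and ribbon Higman--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F36, 20J05, 55P35, 55R80, 57K20}
\keywords{Braided Thompson group, ribbon Higman--Thompson groups, asymptotic mapping class groups, big mapping class groups, acyclic groups, homological stability, scanning.}

\begin{document}

\begin{abstract}
We identify the homology of the braided, ribbon and oriented ribbon Higman--Thompson groups with that of double loop spaces of explicit finite complexes. In particular, the braided Thompson group of Brin and Dehornoy is acyclic, and the braided Higman--Thompson groups satisfy homological stability. This answers questions of Skipper and Wu and strengthens their stability theorem. More generally, we identify the homology of the asymptotic mapping class groups of every compact oriented surface, closed or not. The same method shows that the mapping class group of a compact surface minus a Cantor set has the homology of the classifying space of the homeomorphism group of the surface.
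\end{abstract}

\maketitle

\section*{Introduction}

The homology of the Higman--Thompson groups $V_{d,r}$ was found by Szymik and Wahl \cite{SzW19}. It does not depend on $r$, and it is the homology of a component of the infinite loop space of the mod $(d-1)$ Moore spectrum. In particular Thompson's group $V=V_{2,1}$ is acyclic. Further approaches are given in \cite{Li25,KLMMS,Del25}. If the permutations in the definition of $V_{d,r}$ are replaced by braids, one obtains the braided Thompson group $bV=bV_{2,1}$ of Brin and Dehornoy \cite{Br07,Deh06} and the braided Higman--Thompson groups $bV_{d,r}$ \cite{AC22,SW23}. Ribbon braids give the ribbon groups $RV_{d,r}$ and their oriented subgroups $RV^+_{d,r}$ \cite{Th17,SW23}. All of these are of type $F_\infty$ \cite{BFM+16,Th17,SW23}, but much less has been known about their homology.

In \cite{SW21}, Skipper and Wu attached to each compact surface $\Sigma$ two asymptotic mapping class groups $\CB V_{d,r}(\Sigma)\leq \CH V_{d,r}(\Sigma)$, extending constructions of Funar--Kapoudjian \cite{FK04} and Aramayona--Funar \cite{AF21}. For the disk these are $RV^+_{d,r}$ and $RV_{d,r}$. The main theorem of \cite{SW21} says that $RV_{d,r}\to RV_{d,r+1}$ and $RV^+_{d,r}\to RV^+_{d,r+1}$ are homology isomorphisms for all abelian coefficients. It does not say what the homology is, and its proof does not cover $bV_{d,r}$. The introduction of that paper raises the following problems.

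\begin{ques*}
What is the homology of the ribbon Higman--Thompson groups? Does homological stability hold for $bV_{d,r}$? Is $bV$ acyclic?
\end{ques*}

We answer all three. Write $P^n(m)=S^{n-1}\cup_m e^n$ for the Moore space and $\Omega^2_0$ for the base component of the double loop space. A map is \emph{acyclic} if it induces an isomorphism in homology for every local coefficient system on its target.

\begin{thm*}[\ref{thm-disk}]
For all $d\geq 2$ and $r\geq 1$ there are acyclic maps
\begin{align*}
B(bV_{d,r})&\longrightarrow \Omega^2_0P^3(d-1),\\
B(RV^+_{d,r})&\longrightarrow \Omega^2_0\big(P^3(d-1)\vee P^4(d-1)\big),\\
B(RV_{d,r})&\longrightarrow \Omega^2_0Y^{\CH}.
\end{align*}
Here $Y^{\CH}$ is the reduced mapping torus of an explicit involution of $P^3(d-1)$. For even $d$ it is homotopy equivalent to $P^3(d-1)\vee P^4(d-1)$.
\end{thm*}

\begin{cor*}[\ref{cor-stab}, \ref{cor-acyclic}]
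The groups $bV_{d,r}$, $RV^+_{d,r}$ and $RV_{d,r}$ are acyclic if and only if $d=2$. In general their homology groups in positive degrees are finite and annihilated by a power of $d-1$. For all $r\geq 1$, the inclusion $bV_{d,r}\to bV_{d,r+1}$ is an isomorphism on homology in all degrees and for all abelian coefficients.
\end{cor*}

The ribbon cases are instances of a theorem about arbitrary surfaces.

\begin{thm*}[\ref{thm-surface}, \ref{cor-surface}]
Let $\Sigma$ be a compact connected oriented surface, possibly closed, and let $G$ be $\CB V_{d,r}(\Sigma)$ or $\CH V_{d,r}(\Sigma)$. There is an acyclic map
\[BG\longrightarrow \Gamma_r\hq\Diff(\Sigma),\]
where $\Gamma_r$ is a component of the space of compactly supported sections of a bundle over the interior of $\Sigma$ with fiber $P^3(d-1)\vee P^4(d-1)$ or $Y^{\CH}$, respectively. Consequently $BG\to B\Diff(\Sigma)$ is an isomorphism on homology with coefficients in $\BZ[\frac1{d-1}]$.
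\end{thm*}

For $d=2$ and $\Sigma$ closed of genus $g$, Aramayona and Funar identified $H_k(G)$ with the stable homology of mapping class groups when $k\leq 2g/3$ \cite[Theorem 1.4]{AF21}. The theorem covers all degrees and all genera. For example, the universal mapping class group of genus zero of \cite{FK04} has the integral homology of $BSO(3)$.

The groups $G$ are dense in the mapping class group of $\Sigma$ minus a Cantor set $\CC$ \cite[Theorem 3.20]{SW21}. Palmer and Wu computed the homology of this larger group for the disk and for the plane \cite{PW24}. Calegari and Chen computed $H_1$ for all surfaces of finite type and $H_2$ for the sphere \cite{CC22,CC21}. Using the disk case of Palmer and Wu as input, we obtain the following.

\begin{thm*}[\ref{thm-big}, \ref{cor-big}]
For every compact connected oriented surface $\Sigma$, the natural map $B\Map(\Sigma\setminus\CC)\to B\Homeo(\Sigma)$ is acyclic. The inclusions of $\CB V_{d,r}(\Sigma)$ and $\CH V_{d,r}(\Sigma)$ in $\Map(\Sigma\setminus \CC)$ are isomorphisms on homology with coefficients in $\BZ[\frac1{d-1}]$.
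\end{thm*}

\begin{rem*}
\begin{enumerate}
\item For $d\geq 3$ the answer has the same form as that of Szymik and Wahl: it reduces the calculation to the homology of a classical space. We work out $H_1$ in closed form (Proposition \ref{prop-H1}), but not the higher groups.
\item The stability theorem of \cite{SW21} is not used, and is recovered in Corollary \ref{cor-stab}.
\item Palmer and Wu mention work in progress by Calegari, Chen and Wahl on topics close to \cite{PW24}. We have not seen that work.
\end{enumerate}
\end{rem*}

Our classifying space consists of configurations of disks in which each disk grows older and eventually splits into $d$ disks. It is a configuration space form of the Stein--Farley complex \cite{St92,Fa03,BFM+16}, and it can be viewed as the result of attaching one cell to a free $E_2$-algebra in the sense of Kupers and Miller \cite{KM18}. Its stable homology is found by Segal's scanning method \cite{Seg73}, which Delarue has applied to $V_{d,r}$ using a different model \cite{Del25}. For related passages from disks to general manifolds, see \cite{Mi15,KM18}. The step that replaces the usual highly connected complexes is an induction on the homotopy fiber of the scanning map. Since any configuration can be split into at least two pieces, the lowest homology of that fiber is generated by products, and the group completion theorem forces these products to vanish.

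\subsection*{Outline of paper}
Section \ref{sec-tools} collects the homotopy theory we need. Section \ref{sec-groups} describes the three families of groups in terms of disks, and Section \ref{sec-model} constructs their classifying spaces. In Section \ref{sec-homology} we prove that the scanning map is acyclic and deduce the main results. Section \ref{sec-big} treats big mapping class groups.

\subsection*{Notation and convention}
We fix $d\geq 2$ and put $m=d-1$. Surfaces are smooth and oriented, $\Sigma$ is a compact connected surface, and $D\subset\BC$ is the closed unit disk. Elements of $\Homeo(\Sigma)$ preserve the orientation and fix $\partial\Sigma$ pointwise. Elements of $\Diff(\Sigma)$ also agree with the identity to infinite order along $\partial \Sigma$. The inclusion of these groups is a weak equivalence, and $\Map(\Sigma)$ is their group of components. We write $\simeq$ for weak equivalence and $Z\hq G$ for the Borel construction. Spaces are compactly generated. The simplicial spaces we use are good, so realization preserves levelwise weak equivalences. A module over a group is \emph{abelian} if the commutator subgroup acts trivially.

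\section{Homotopy tools}\label{sec-tools}

This section contains the general results used later. None of them involves Thompson groups.

\subsection{Covering by disks}
We use the following form of the Seifert--van Kampen theorem.

\begin{thm}[{\cite[Theorem A.3.1]{Lu17}; see also \cite{DI04}}]\label{thm-svk}
Let $U\mapsto Z_U$ be an order preserving map from a poset $\CP$ to the open subsets of a space $Z$. Suppose that for each $z\in Z$ the poset $\{U: z\in Z_U\}$ is nonempty and directed downwards. Then $\hocolim_{\CP}Z_U\to Z$ is a weak equivalence.
\end{thm}

Let $M$ be a connected surface without boundary. An \emph{open disk} in $M$ is an open subset homeomorphic to $\BC$.

\begin{defn}
Let $\CU(M)$ be the poset of finite disjoint unions of open disks in $M$, and $\CL(M)$ the poset of finite disjoint unions of closed disks. Both contain the empty set and are ordered by inclusion. A subset of $M$ \emph{fills} $U\in \CU(M)$ if it is contained in $U$ and meets every component of $U$. Let $\CD(M)$ be the set of $U\in\CU(M)$ with at least two components, ordered by declaring $U\leq U'$ if $U$ fills $U'$.
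\end{defn}

\begin{rem}\label{rem-fill}
Let $Z\subset M$ be a Cantor set, or a finite disjoint union of closed disks and points with at least two components. Then $Z$ fills arbitrarily small neighborhoods belonging to $\CD(M)$; for Cantor sets see \cite[Chapter 13]{Mo77}. Hence the elements of $\CD(M)$ filled by $Z$ form a nonempty poset which is directed downwards.
\end{rem}

The next proof is a variant of the Beilinson--Drinfeld argument that the Ran space is contractible \cite[3.4.1]{BD04}.

\begin{lem}\label{lem-ran}
For each $L\in\CL(M)$, the subposet $\CD_L=\{U\in\CD(M):L\subset U\}$ is contractible. In particular $\CD(M)$ is contractible.
\end{lem}

\begin{proof}
Let $R$ be the space of subsets of $M$ that have the form $L\cup S$ with $S$ finite and have at least two components, with the Hausdorff topology. For $U\in\CD_L$, let $R_U\subset R$ be the open subset of those sets that fill $U$. By Theorem \ref{thm-svk} and Remark \ref{rem-fill}, $\hocolim_{\CD_L}R_U\simeq R$. It therefore suffices to show that $R$ and all the $R_U$ are weakly contractible.

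Let $R'$ be one of these spaces. It is nonempty and closed under unions. Given $Z,Z'\in R'$, we join $Z$ to $Z\cup Z'$ by adding the missing points one at a time. Each new point starts in $Z$ and travels along a path in $M$, respectively in $U$. Thus $R'$ is path connected. For $\pi=\pi_k(R',Z)$ with $k\geq1$, union induces a homomorphism $\mu:\pi\times\pi\to\pi$. Put $\varphi(a)=\mu(a,1)=\mu(1,a)$. Since union is idempotent, $a=\varphi(a)^2$. Since it is associative, $\varphi(\varphi(a))=\varphi(a)$. Applying the first identity to $\varphi(a)$ gives $\varphi(a)=\varphi(a)^2$. Hence $\varphi(a)=1$ and $a=1$.
\end{proof}

Now consider a fiber bundle over $M$ with simply connected fibers and a base section. For compact $L\subset M$, let $\Gamma_L$ be the space of sections that agree with the base section outside $L$. For open $U$, let $\Gamma(U)$ be the colimit of the $\Gamma_L$ over all compact $L\subset U$.

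\begin{thm}[Nonabelian Poincar\'e duality, {\cite[Theorem 5.5.6.6]{Lu17}; see also \cite{AF15}}]\label{thm-npd}
The map $\hocolim_{U\in \CU(M)}\Gamma(U)\to\Gamma(M)$ is a weak equivalence.
\end{thm}

We need the same statement for $\CD(M)$; compare \cite[\S5.5.4]{Lu17}.

\begin{prop}\label{prop-sections}
The map $\hocolim_{U\in \CD(M)}\Gamma(U)\to\Gamma(M)$ is a weak equivalence.
\end{prop}

\begin{proof}
For $U\in\CU(M)$, the $L\in\CL(M)$ contained in $U$ are cofinal among the compact subsets of $U$, so $\hocolim_{L\subset U}\Gamma_L\simeq\Gamma(U)$. Let $\CP$ be $\CD(M)$ or $\CU(M)$, and put $\CP_L=\{U\in\CP:L\subset U\}$. Exchanging the two homotopy colimits, we find that $\hocolim_{\CP}\Gamma(U)$ is weakly equivalent to the realization of
\[[q]\longmapsto\coprod_{L_0\subseteq\dots\subseteq L_q}\Gamma_{L_0}\times|\CP_{L_q}|,\]
naturally in $\CP$. The posets $\CP_L$ are contractible in both cases: for $\CD(M)$ by Lemma \ref{lem-ran}, and for $\CU(M)$ because they are nonempty and directed downwards. Hence $\CD(M)\to\CU(M)$ induces a weak equivalence of homotopy colimits, and Theorem \ref{thm-npd} applies.
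\end{proof}

\subsection{Acyclic maps}
For $n\geq-1$, call a map $f:A\to B$ \emph{$n$-acyclic} if each of its homotopy fibers $F_b$ is nonempty and has $\widetilde H_i(F_b;\BZ)=0$ for $i\leq n$. A map is acyclic if and only if it is $n$-acyclic for all $n$. An acyclic map is bijective on $\pi_0$, and surjective with perfect kernel on $\pi_1$.

The groups $\widetilde H_n(F_b;\BZ)$ form a local system $h_n(f)$ on $B$. A commutative square from $f$ to $f'$ induces a map $h_n(f)\to h_n(f')$. A homotopy through commutative squares changes this map only by transport along paths, and so does not change its kernel.

\begin{lem}\label{lem-fiber}
Let $f_U:A_U\to B_U$ be a map of diagrams indexed by a poset, and let $f:A\to B$ be the induced map of homotopy colimits. Suppose that $n\geq0$ and that every $f_U$ is $(n-1)$-acyclic. Then $f$ is $(n-1)$-acyclic. If in addition every map $h_n(f_U)\to h_n(f)$ is zero, then $f$ is $n$-acyclic.
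\end{lem}

\begin{proof}
Fix $b\in B$, and let $A'_U$ and $B'_U$ be the homotopy fibers over $b$ of $A_U\to B$ and $B_U\to B$. Homotopy colimits commute with homotopy base change, so $\hocolim A'_U\simeq F_b$ and $\hocolim B'_U\simeq *$. The map $A'_U\to B'_U$ is a base change of $f_U$. The relative Serre spectral sequence gives
\[H_i(B'_U,A'_U)=0\quad(i\leq n),\qquad H_{n+1}(B'_U,A'_U)=H_0(B'_U;h_n(f_U)).\]
The spectral sequence of the homotopy colimit now shows that $F_b$ is nonempty, that $\widetilde H_i(F_b)=0$ for $i<n$, and that $\widetilde H_n(F_b)$ is a quotient of $\bigoplus_UH_0(B'_U;h_n(f_U))$. A point of $B'_U$ is a point $b'\in B_U$ together with a path to $b$. The corresponding map $h_n(f_U)_{b'}\to\widetilde H_n(F_b)$ is $h_n(f_U)\to h_n(f)$ followed by transport along that path. This proves the second assertion.
\end{proof}

\subsection{Group completion}
Let $R_l=(0,l)\times(0,1)\subset\BC$. When we regard $\Omega^2Z$ as a monoid, we mean the space of pairs $(l,f)$ with $l\geq 0$ and $f:(\overline R_l,\partial \overline R_l)\to(Z,*)$, under concatenation. For simply connected $Z$ there is a natural weak equivalence $B(\Omega^2Z)\to\Omega Z$.

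\begin{thm}[\cite{Seg73}]\label{thm-segal}
Let $O$ be a finite complex. Let $C(O)$ be the monoid of pairs $(l,c)$, where $c$ is a finite set of disjoint round disks in $R_l$ with labels in $O$. The collapse map $C(O)\to\Omega^2(S^2\wedge O_+)$ induces a weak equivalence of classifying spaces.
\end{thm}

\begin{thm}[\cite{MS76}, {\cite[Theorem 1.1]{RW13}}]\label{thm-gc}
Let $A$ be a homotopy commutative topological monoid such that $\pi_0A$ is generated by the class of a point $x$. Let $s:A\to A'$ be a homomorphism to a grouplike monoid which induces a weak equivalence $BA\to BA'$. Then the induced map from the telescope of right multiplication by $x$ on $A$ to the telescope of right multiplication by $s(x)$ on $A'$ is acyclic.
\end{thm}

\section{The braided and ribbon groups in terms of disks}\label{sec-groups}

In this section we give one description that covers all three families of groups.

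\subsection{Configurations and expansions}
Define embeddings $j_1,\dots,j_d:D\to D$ by
\[j_i(z)=\frac{2i-d-1}{d}+\frac{z}{2d}.\]
Their images are disjoint and lie in the interior of $D$, and $j_i(-z)=-j_{d+1-i}(z)$.

\begin{defn}
Let $M$ be a surface without boundary. We consider three types of \emph{disks} in $M$.
\begin{itemize}
\item A disk of type $\CB$ is an orientation preserving smooth embedding $e:D\to M$.
\item A disk of type $\CH$ is such an embedding up to precomposition with $z\mapsto-z$.
\item A disk of type $b$ is an embedding $z\mapsto a+\rho z$ with $\rho>0$. In this type $M$ is always an open subset of $\BC$.
\end{itemize}
The \emph{children} of $e$ are the disks $ej_1,\dots,ej_d$. A \emph{configuration} is a finite set $c$ of disks of one type with disjoint images. An \emph{expansion} of $c$ is obtained by replacing a disk by its children, finitely many times.
\end{defn}

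The set of children is well defined in type $\CH$ by the symmetry of the $j_i$. The expansions of $c$ correspond to finite $d$-ary forests with one root for each disk of $c$. Any two of them have a common expansion. So having a common expansion is an equivalence relation, and we write $[c]$ for the class of $c$. If $c$ is nonempty, the points covered by every expansion of $c$ form a Cantor set $\CC(c)$, which depends only on $[c]$.

\subsection{The groups}
Fix a type and $r\geq1$, and let $M$ be the interior of $\Sigma$. In type $b$ we take $\Sigma=D$.

Let $\CG$ be the following groupoid. Its objects are the nonempty configurations $c$ in $M$ with $|c|\equiv r\pmod m$. In types $\CB$ and $\CH$, the morphisms $c\to c'$ are the path components of $\{g\in\Diff(\Sigma):gc=c'\}$. In type $b$ we keep only those components that arise by isotopy extension from a path of configurations of type $b$. For $\Sigma=D$ and $|c|=n$, the automorphism group of $c$ is the braid group $B_n$ in type $b$, the oriented ribbon braid group $RB_n^+$ in type $\CB$, and the ribbon braid group $RB_n$ in type $\CH$.

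A morphism $g:c\to c'$ carries each expansion $\tilde c$ of $c$ to an expansion of $c'$, and defines a morphism $\tilde c\to g\tilde c$. For $\Sigma=D$ this is the operation of splitting a strand or a ribbon into $d$ parallel copies.

\begin{defn}
Let $\CM$ be the groupoid whose objects are the classes $[c]$ of objects of $\CG$. A morphism $[c]\to[c']$ is an isotopy class of homeomorphisms $\Sigma\setminus\CC(c)\to\Sigma\setminus\CC(c')$ that is represented by a morphism of $\CG$ from an expansion of $c$ to an expansion of $c'$. Fix a configuration $c_0$ of $r$ disks, and let $G_r$ be the automorphism group of $[c_0]$ in $\CM$.
\end{defn}

Representatives are composed after passing to a common expansion. Configurations with equally many disks are isomorphic in $\CG$, so $\CM$ is connected.

\begin{lem}\label{lem-faithful}
The functor $\CG\to\CM$ is faithful.
\end{lem}

\begin{proof}
An automorphism of $c$ that is trivial in $\CM$ fixes $\CC(c)$ pointwise, and hence fixes every disk of $c$ pointwise. It therefore comes from the mapping class group of the compact surface obtained by removing the interiors of these disks. That group injects into $\Map(\Sigma\setminus\CC(c))$, because no complementary component is a disk, a once-punctured disk or an annulus; see \cite[\S3.6]{FM12} and \cite[Proposition 3.18]{SW21}.
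\end{proof}

The surface $\Sigma\setminus\CC(c_0)$ is the surface $\Sigma^\infty_{d,r}$ of \cite[Section 3]{SW21}. The admissible subsurfaces are the complements of the expansions of $c_0$, the seams come from the real axis, and the visible side comes from the upper half of $D$. Up to isotopy, an asymptotically rigid homeomorphism is a diffeomorphism that has the form $e'\circ e^{-1}$ on each disk $e$ of some expansion. In the quasi-rigid case the rotation $z\mapsto-z$ may be inserted. Thus
\[G_r=\CB V_{d,r}(\Sigma)\ \text{ in type }\CB,\qquad G_r=\CH V_{d,r}(\Sigma)\ \text{ in type }\CH.\]
For $\Sigma=D$ these groups are $RV^+_{d,r}$ and $RV_{d,r}$ by \cite[Theorem 3.24]{SW21}.

In type $b$, choose the disks of $c_0$ with centers on the real axis. An element of $G_r$ is then given by two forests with $r$ roots and a braid joining their leaves. If two such triples define the same element, expand them until their first forests agree. The second forests then agree because the two actions on $\CC(c_0)$ agree, and the braids agree by Lemma \ref{lem-faithful}. So $G_r$ is the group of braided paired forest diagrams modulo expansion, that is, $G_r=bV_{d,r}$.

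\section{A geometric model for the classifying spaces}\label{sec-model}

We now build a space which is a classifying space for $G_r$ after division by $\Diff(\Sigma)$, and which can be assembled from its restrictions to open disks.

\subsection{Disks with ages}
Let $\Delta^1_p$ be the set of monotone maps $[p]\to[1]$, and let $\mathbf 0$ and $\mathbf 1$ be the constant ones.

\begin{defn}
For a surface $M$ without boundary, let $X_p(M)$ be the space of nonempty configurations in $M$ in which every disk has a label in $\Delta^1_p\setminus\{\mathbf 1\}$, with the $C^\infty$ topology. A simplicial operator acts on the labels, and then each disk whose label has become $\mathbf 1$ is replaced by its children, labeled $\mathbf 0$. Let $X(M)$ be the realization of the simplicial space $X_\bullet(M)$.
\end{defn}

Degeneracies are inclusions of unions of components, so $X_\bullet(M)$ is good. Realization commutes with finite products and colimits. Hence $X(M)$ is the space of nonempty configurations in which each disk has an \emph{age} in $[0,1]$, where a disk of age $1$ is identified with its $d$ children, all of age $0$.

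Letting all ages increase at unit speed, with each disk splitting when it reaches age $1$, defines a semiflow $\Phi_u$ on $X(M)$ for $u\geq0$. To check continuity for $u\leq1$, divide each cube of ages, multiplied by the time interval, into the closed pieces on which a given set of disks has split. On each piece the new ages are affine functions, and the formulas agree on overlaps.

Expansion preserves the number of disks modulo $m$. If $M$ is connected, the path components of $X(M)$ are therefore the subspaces $X(M)_r$, $r\in\BZ/m$, on which this number is congruent to $r$.

\begin{lem}\label{lem-local}
\leavevmode
\begin{enumerate}
\item An inclusion $V\subset V'$ of open disks induces a weak equivalence $X(V)\to X(V')$.
\item For connected $M$, taking unions defines a weak equivalence
\[\hocolim_{U\in\CD(M)}\prod_{V\in\pi_0U}X(V)\longrightarrow X(M).\]
\end{enumerate}
\end{lem}

\begin{proof}
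(1) Recording the centers of the disks, and in types $\CB$ and $\CH$ their tangent directions, is a weak equivalence from $X_p(V)$ to a space of labeled configurations of points. On such spaces the inclusion is a weak equivalence, since it is isotopic to a diffeomorphism.

(2) The product $\prod_VX_p(V)$ is the open subspace of $X_p(M)$ of configurations that fill $U$. These subspaces cover the space $X^{\geq2}_p(M)$ of configurations with at least two disks. By Theorem \ref{thm-svk} and Remark \ref{rem-fill}, their homotopy colimit is weakly equivalent to $X_p^{\geq2}(M)$. All these subspaces are preserved by the simplicial operators, so we may realize. Finally, $\Phi_u$ preserves $X^{\geq2}(M)$, and $\Phi_1$ maps $X(M)$ into it. Hence $X^{\geq2}(M)\to X(M)$ is a homotopy equivalence.
\end{proof}

\subsection{The homotopy type of the model}
Let $M$ again be the interior of $\Sigma$.

\begin{thm}\label{thm-model}
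In types $\CB$ and $\CH$ we have $X(M)_r\hq\Diff(\Sigma)\simeq BG_r$. In type $b$ we have $X(M)_r\simeq BG_r$.
\end{thm}

\begin{proof}
Let $\CG_p$ be the groupoid whose objects are the points of $X_p(M)_r$ and whose morphisms are the label preserving morphisms of $\CG$. These form a simplicial groupoid.

\textbf{Step 1: reduction to $|B\CG_\bullet|$.} In types $\CB$ and $\CH$, let $\CT_p$ be the action groupoid of $\Diff(\Sigma)$ on $X_p(M)_r$, with the discrete topology on objects and the $C^\infty$ topology on each morphism space. There are simplicial maps
\[X_p(M)_r\hq\Diff(\Sigma)\longleftarrow B\CT_p\longrightarrow B\CG_p.\]
By the isotopy extension theorem \cite{Pa60}, the orbits are open and the orbit maps are fiber bundles. So the left map is a weak equivalence. The stabilizer of a configuration is a finite extension of the diffeomorphism group, relative to the boundary, of a connected surface with nonempty boundary. Its components are contractible \cite{ES70}, so the right map is a weak equivalence too. In type $b$, each component of $X_p(M)_r$ is a configuration space of colored points in a disk. It is aspherical, and the fundamental groupoid of $X_p(M)_r$ is $\CG_p$. In every type it remains to show that $|B\CG_\bullet|\simeq BG_r$.

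\textbf{Step 2: a covering space.} Let $\CF_p$ be the groupoid of pairs $(c,\mu)$, where $c$ is an object of $\CG_p$ and $\mu:[c]\to[c_0]$ is a morphism of $\CM$. Its morphisms are the morphisms of $\CG_p$ compatible with the maps $\mu$. Simplicial operators do not change $[c]$, so $\CF_\bullet$ is a simplicial groupoid. The group $G_r$ acts freely on its nerve by postcomposition, and the quotient is the nerve of $\CG_\bullet$ because $\CM$ is connected. By Lemma \ref{lem-faithful}, objects of $\CF_p$ have no nontrivial automorphisms. Hence
\[|B\CF_\bullet|\simeq S:=|\pi_0\CF_\bullet|,\]
and it suffices to show that $S$ is contractible. A point of $S$ is an isomorphism class of pairs $(c,\mu)$ with an age for each disk of $c$, subject to the same identification as before. In particular $\Phi_u$ is defined on $S$.

\textbf{Step 3: contractibility.} Let $E\subset S$ be the subcomplex of points represented by pairs $(c,\id)$ with $c$ an expansion of $c_0$. Distinct labeled expansions are not isomorphic in $\CF_p$. Indeed, an isomorphism fixes $\CC(c_0)$ pointwise, and a descendant of a disk of $c_0$ is determined by its intersection with $\CC(c_0)$. So $E$ is simply the complex of expansions of $c_0$ with ages.

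Say that the disks of $c_0$ have generation $0$, their children generation $1$, and so on. Let $E^k\subset E$ be the subcomplex of points that can be written using only disks of generation less than $k$ and disks of generation $k$ and age $0$. Then $E^0$ is a point. Every point of $E^{k+1}$ can be written using disks of generation at most $k$, with ages in $[0,1]$. Scaling the ages of the disks of generation $k$ down to $0$ is a deformation retraction of $E^{k+1}$ onto $E^k$. Hence $E=\bigcup_kE^k$ is contractible.

A compact subset of $S$ is covered by the cubes of ages of finitely many pairs $(c,\mu)$. For such a pair, represent $\mu$ by a morphism $g:\tilde c\to\tilde c_0$ of $\CG$ between expansions of $c$ and $c_0$. Once $u$ is large, $\Phi_u$ sends every point of the cube to a point whose configuration $c'$ is an expansion of $\tilde c$. Then $g$ gives an isomorphism $(c',\mu)\cong(gc',\id)$, so this point lies in $E$. Thus every compact subset of $S$ flows into $E$, and $S$ is contractible.
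\end{proof}

\section{The homology of the braided and ribbon groups}\label{sec-homology}

In this section we map $X(M)$ to a space of sections and show that the map is acyclic.

\subsection{The scanning map}
Write $S^2=D/\partial D$. Let $\phi:S^2\to S^2$ be equal to $j_i^{-1}$ on $j_i(D)$ for each $i$, and to the base point elsewhere. It has degree $d$ and commutes with $z\mapsto-z$. Its reduced mapping torus
\[P=(S^2\wedge[0,1]_+)\big/\big((z,1)\sim(\phi(z),0)\big)\]
is homotopy equivalent to $P^3(m)$, and $z\mapsto -z$ defines an involution of $P$.

\begin{defn}
Put
\[Y^b=P,\qquad Y^{\CB}=P\wedge S^1_+,\qquad Y^{\CH}=(P\wedge S^1_+)/\{\pm1\},\]
where $-1$ acts on both factors. We write $Y$ for the space of the type under consideration. Replacing $S^1$ by the circle of tangent directions at $x\in M$ gives a bundle over $M$ with fiber $Y$ and a base section; in type $b$ we take the trivial bundle. Let $\Gamma(M)$ be its space of compactly supported sections.
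\end{defn}

\begin{lem}\label{lem-Y}
The space $Y$ is simply connected. Its reduced homology is $\BZ/m$ in degree $2$, is $\BZ/m$ in degree $3$ in types $\CB$ and $\CH$, and vanishes otherwise. Moreover $Y^{\CB}\simeq P^3(m)\vee P^4(m)$, and $Y^{\CH}\simeq Y^{\CB}$ if $m$ is odd.
\end{lem}

\begin{proof}
Since $P$ is homotopy equivalent to a suspension, $P\wedge S^1_+\simeq P\vee(P\wedge S^1)$. The space $Y^{\CH}$ is the reduced mapping torus of the involution of $P$, which acts trivially on homology. Its homology is therefore given by the Wang sequence. The quotient map $Y^{\CB}\to Y^{\CH}$ is an isomorphism on $H_2$ and multiplication by $2$ on $H_3$.
\end{proof}

\begin{defn}
The \emph{scanning map} $s_M:X(M)\to\Gamma(M)$ sends a configuration with ages to the following section. At a point $e(z)$ of a disk $e$ of age $t$, its value is $[z,t,v]$, where $v$ is the direction of the image of $1\in T_zD=\BC$ under the derivative of $e$. In type $b$ we omit $v$. Outside the disks its value is the base point.
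\end{defn}

In type $\CH$, reparametrizing $e$ replaces $(z,v)$ by $(-z,-v)$, so the value is well defined. The relation $(z,1)\sim(\phi(z),0)$ says exactly that a disk of age $1$ and its children of age $0$ give the same section. Thus $s_M$ is well defined and continuous. It is compatible with inclusions of open subsets and with disjoint unions. In types $\CB$ and $\CH$ it is equivariant for orientation preserving diffeomorphisms.

For an open disk $V$ we have $\Gamma(V)\simeq\Omega^2Y$, and inclusions of open disks induce weak equivalences on $\Gamma$. Together with Lemma \ref{lem-local}(1), this shows that every $s_V$ is weakly equivalent to $s_{\BC}$. A single disk scans to a generator of $\pi_2Y=\BZ/m$, so $s_\BC$ is bijective on $\pi_0$.

\subsection{The stable calculation}
Fix a disk $a_0$ of age $0$ in $R_1$, and let $a_k$ be its translate by $k$. Adding $a_k$ and its section gives maps $X(R_k)\to X(R_{k+1})$ and $\Gamma(R_k)\to\Gamma(R_{k+1})$.

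\begin{prop}\label{prop-stable}
The scanning map $\hocolim_kX(R_k)\to\hocolim_k\Gamma(R_k)$ is acyclic.
\end{prop}

\begin{proof}
Let $A_p$ be the monoid of pairs $(l,c)$, where $l\geq0$ and $c$ is either empty or a point of $X_p(R_l)$. Put $A=|A_\bullet|$. In types $b$, $\CB$, $\CH$ respectively, let
\[T=S^2,\quad S^2\wedge S^1_+,\quad (S^2\wedge S^1_+)/\{\pm1\},\qquad\text{and}\qquad O=*,\quad S^1,\quad S^1/\{\pm1\}.\]
Then $T\cong S^2\wedge O_+$, in the last two types by $[z,v]\mapsto(vz,[v])$.

Let $Y_p$ be the wedge of copies of $T$ indexed by $\Delta^1_p\setminus\{\mathbf1\}$. Simplicial operators act on the indices, and a copy whose index has become $\mathbf 1$ is mapped by $\phi\wedge\id$ to the copy indexed by $\mathbf 0$. Then $|Y_\bullet|=Y$. The formula for the scanning map, with labels in place of ages, gives homomorphisms $A_p\to\Omega^2Y_p$. They are simplicial in $p$, and after realization they induce the scanning map $s:A\to\Omega^2Y$.

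The submonoid of $A_p$ formed by the disks $z\mapsto a+\rho vz$, with $\rho>0$ and $|v|=1$, is weakly equivalent to $A_p$. It is the monoid $C(O\times\{0,\dots,p\})$, and on it scanning is the collapse map. By Theorem \ref{thm-segal}, $BA_p\to\Omega Y_p$ is a weak equivalence. Since each $Y_p$ is connected, realization commutes with looping \cite[Theorem 12.3]{May72}, and so
\[BA\cong|BA_\bullet|\simeq|\Omega Y_\bullet|\simeq\Omega Y.\]
By naturality, this composite is $Bs$ followed by the equivalence $B(\Omega^2Y)\to\Omega Y$. Hence $Bs$ is a weak equivalence.

The monoid $A$ is homotopy commutative, since two configurations can be shrunk and translated around each other. Also $\pi_0A$ is generated by the class of $(1,a_0)$. So Theorem \ref{thm-gc} applies. Its telescopes are weakly equivalent to those in the statement, because the empty configuration does not survive multiplication by $(1,a_0)$.
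\end{proof}

\subsection{Acyclicity of the scanning map}
Since a disk can be joined to its children by a path, adding one disk is as effective as adding many. The next lemma makes this precise.

\begin{lem}\label{lem-zero}
Let $V\subset\BC$ be an open disk, and let $a\in X(\BC)$ be a configuration disjoint from $V$. The maps $c\mapsto c\cup a$ and $f\mapsto f\cup s(a)$ induce the zero map $h_n(s_V)\to h_n(s_\BC)$ for every $n\geq0$.
\end{lem}

\begin{proof}
We may replace $V$ by a small open square whose closure lies in $V$. After translating and scaling, we may assume that $V=R_1$ and that $a$ lies in the connected surface $N=\BC\setminus\overline R_1$. Let $\xi$ be an element of a stalk of $h_n(s_V)$. Homotopy fibers and homology commute with telescopes. So by Proposition \ref{prop-stable}, adding $a_1\cup\dots\cup a_k$ kills $\xi$ for all large $k$. Choose such a $k$ congruent modulo $m$ to the number of disks of $a$. Then $a$ and $a_1\cup\dots\cup a_k$ are joined by a path in $X(N)$. This path gives a homotopy between the two commutative squares, so adding $a$ also kills $\xi$.
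\end{proof}

\begin{thm}\label{thm-scan}
For every connected surface $M$ without boundary, $s_M:X(M)\to\Gamma(M)$ is acyclic.
\end{thm}

\begin{proof}
For $U\in\CD(M)$ with components $V_1,\dots,V_k$, put $f_U=s_{V_1}\times\dots\times s_{V_k}$. By Lemma \ref{lem-local}(2) and Proposition \ref{prop-sections}, $s_M$ is weakly equivalent to the homotopy colimit of the $f_U$ over $\CD(M)$.

First let $M=\BC$. The map $s_\BC$ is surjective on $\pi_0$, so it is $(-1)$-acyclic. Suppose it is $(n-1)$-acyclic for some $n\geq0$. Then so is $s_V$ for every open disk $V$. A homotopy fiber of $f_U$ is a product $F_1\times\dots\times F_k$ of homotopy fibers of the $s_{V_i}$. By the K\"unneth theorem $f_U$ is $(n-1)$-acyclic, and $\widetilde H_n(F_1\times\dots\times F_k)$ is generated by the images of the groups $\widetilde H_n(F_i)$ under the slice inclusions
\[F_i\longrightarrow F_1\times\dots\times F_k\]
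obtained by fixing a point in each of the other factors. For $n=0$ this holds because we allow all choices of such points.

A point of $F_j$ consists of a configuration $c_j\in X(V_j)$ and a path in $\Gamma(V_j)$. Up to transport along these paths, the composite of a slice inclusion with the map to the homotopy fiber of $s_\BC$ is given by adding $a=\bigcup_{j\neq i}c_j$. This configuration is nonempty because $k\geq2$. By Lemma \ref{lem-zero}, the composite is zero on $\widetilde H_n$. Thus $h_n(f_U)\to h_n(s_\BC)$ is zero for every $U$, and Lemma \ref{lem-fiber} shows that $s_\BC$ is $n$-acyclic. By induction, $s_\BC$ is acyclic.

For general $M$, every $f_U$ is now a product of acyclic maps and so is acyclic. The first part of Lemma \ref{lem-fiber} finishes the proof.
\end{proof}

\subsection{The main results}
Let $M$ be the interior of $\Sigma$, and let $\Gamma(M)_r$ be the path component of $\Gamma(M)$ containing the image of $X(M)_r$.

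\begin{thm}\label{thm-surface}
Let $\Sigma$ be a compact connected oriented surface, $d\geq2$ and $r\geq1$. Scanning in types $\CB$ and $\CH$ respectively induces acyclic maps
\[B\big(\CB V_{d,r}(\Sigma)\big)\to\Gamma(M)_r\hq\Diff(\Sigma),\qquad B\big(\CH V_{d,r}(\Sigma)\big)\to\Gamma(M)_r\hq\Diff(\Sigma).\]
\end{thm}

\begin{proof}
The map $X(M)_r\to\Gamma(M)_r$ is equivariant, and passing to Borel constructions does not change its homotopy fibers. Apply Theorems \ref{thm-scan} and \ref{thm-model}.
\end{proof}

\begin{thm}\label{thm-disk}
For all $d\geq2$ and $r\geq1$ there are acyclic maps
\[B(bV_{d,r})\to\Omega^2_0Y^b,\qquad B(RV^+_{d,r})\to\Omega^2_0Y^{\CB},\qquad B(RV_{d,r})\to\Omega^2_0Y^{\CH}.\]
Here $Y^b\simeq P^3(d-1)$ and $Y^{\CB}\simeq P^3(d-1)\vee P^4(d-1)$, and $Y^{\CH}\simeq Y^{\CB}$ for even $d$.
\end{thm}

\begin{proof}
Take $\Sigma=D$. The group $\Diff(D)$ is contractible \cite{Sm59}, so $BG_r\simeq X(M)_r$ in all three types by Theorem \ref{thm-model}. All components of $\Gamma(M)\simeq\Omega^2Y$ are homotopy equivalent. Apply Theorem \ref{thm-scan} and Lemma \ref{lem-Y}.
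\end{proof}

If $\partial\Sigma\neq\emptyset$, attach an external collar to one boundary component to get $\Sigma'\cong\Sigma$, and place a new disk $a$ in the collar. Extension by the identity defines the stabilization map $G_r\to G_{r+1}$. For $\Sigma=D$ it is the usual inclusion, which adds a root.

\begin{cor}\label{cor-stab}
Let $G_r$ be $bV_{d,r}$, or $\CB V_{d,r}(\Sigma)$ or $\CH V_{d,r}(\Sigma)$ with $\partial\Sigma\neq\emptyset$. Then $H_i(G_r;N)\to H_i(G_{r+1};N)$ is an isomorphism for all $i\geq0$, all $r\geq1$ and all abelian $G_{r+1}$-modules $N$.
\end{cor}

\begin{proof}
Let $M'$ be the interior of $\Sigma'$. In the model of Theorem \ref{thm-model}, stabilization is induced by $c\mapsto c\cup a$. It covers the map $\Gamma(M)_r\to\Gamma(M')_{r+1}$ given by $f\mapsto f\cup s(a)$. This is a weak equivalence: gluing a section representing $-[s(a)]\in\pi_2Y$ into a further collar gives an inverse up to collar inclusions. The map $\Diff(\Sigma)\to\Diff(\Sigma')$ is a weak equivalence as well. So the acyclic maps of Theorems \ref{thm-surface} and \ref{thm-disk} carry stabilization to a weak equivalence. On $\pi_1$ they have perfect kernels, so $N$ is pulled back from a local system on the target.
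\end{proof}

\begin{cor}\label{cor-surface}
Let $G_r$ be $\CB V_{d,r}(\Sigma)$ or $\CH V_{d,r}(\Sigma)$. The map $BG_r\to B\Diff(\Sigma)$ induces an isomorphism on homology with coefficients in any $\BZ[\frac1m][\Map(\Sigma)]$-module. For $d=2$ it is acyclic.
\end{cor}

\begin{proof}
By Lemma \ref{lem-Y} and Serre's theory of classes, each $\pi_i(Y)$ is finite of order dividing a power of $m$. Up to weak equivalence, $\Gamma(M)$ is the space of sections over $\Sigma$ relative to $\partial\Sigma$. Induction over the cells of $\Sigma$ shows that the homotopy groups of $\Gamma(M)_r$ are also finite of order dividing a power of $m$. The same then holds for its reduced homology groups, by Serre's theory for the universal cover and the spectral sequence of the covering. The homotopy fiber of $BG_r\to B\Diff(\Sigma)$ is $X(M)_r$, which has the same homology as $\Gamma(M)_r$. Now apply the Serre spectral sequence.
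\end{proof}

\begin{rem}
Unless $\Sigma$ is the sphere or the torus, $B\Diff(\Sigma)\simeq B\Map(\Sigma)$ \cite{EE69,ES70}. In these cases the groups $\CB V_{2,r}(\Sigma)$ and $\CH V_{2,r}(\Sigma)$ have the integral homology of $\Map(\Sigma)$. For the sphere, $B\Diff(S^2)\simeq BSO(3)$ \cite{Sm59}, and $\CB V_{2,3}(S^2)$ is the group of Funar and Kapoudjian \cite{FK04}.
\end{rem}

We next compute the first homology. The result shows that $m$ must be inverted in Corollary \ref{cor-surface}.

\begin{prop}\label{prop-H1}
For all $r\geq1$, the abelianizations are as follows, where $m=d-1$.
\[
\begin{array}{c|ccc}
 & bV_{d,r} & RV^+_{d,r} & RV_{d,r}\\ \hline
m\text{ odd} & \BZ/m & \BZ/m\oplus\BZ/m & \BZ/m\oplus\BZ/m\\
m\text{ even} & \BZ/2m & \BZ/2m\oplus\BZ/m & \BZ/4m\oplus\BZ/\tfrac m2
\end{array}
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm-disk}, $H_1(G_r)=\pi_3(Y)$. Put $m'=m$ for odd $m$ and $m'=2m$ for even $m$. Since $H_4(Y)=0$, Whitehead's exact sequence \cite{Wh50} reads
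\[0\to\BZ/m'\to\pi_3(Y)\to H_3(Y)\to0,\]
where the kernel is generated by the Hopf map on the bottom cell. With Lemma \ref{lem-Y}, this gives every entry except the last one.

In type $\CH$, the space $T=Y_0$ from the proof of Proposition \ref{prop-stable} is homotopy equivalent to $S^2\vee S^3$. After translation to the base component of $\Omega^2T$, each loop of configurations defines a class in $\pi_3(T)$. Let $\sigma$ be the class of the counterclockwise exchange of two disks, and $\tau$ that of the counterclockwise half turn of one disk. Then $\sigma$ is the Hopf class up to sign, and $\tau$ maps to a generator of $H_3(T)$, which surjects onto $H_3(Y)$. So $\pi_3(Y)$ has order $mm'$, is generated by $\sigma$ and $\tau$, and satisfies $m'\sigma=0$.

The semiflow deforms the half turn of a disk into the rigid half turn of its $d$ children. Hence $\tau=d\tau+\binom d2\sigma$ in $\pi_3(Y)$. The relations $m'\sigma=0$ and $m\tau+\binom d2\sigma=0$ define an abelian group of order $mm'$, so they present $\pi_3(Y)$. For even $m$, the greatest common divisor of $2m$, $m$ and $\binom d2$ is $m/2$, which gives the last entry.
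\end{proof}

\begin{cor}\label{cor-acyclic}
Let $G$ be $bV_{d,r}$, $RV^+_{d,r}$ or $RV_{d,r}$. For $i>0$, the group $H_i(G;\BZ)$ is finite and annihilated by a power of $d-1$. The group $G$ is acyclic if and only if $d=2$. In particular, the braided Thompson group $bV$ is acyclic.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm-disk}, as in the proof of Corollary \ref{cor-surface}. It gives acyclicity for $d=2$. For $d\geq3$ we have $H_1(G)\neq0$ by Proposition \ref{prop-H1}.
\end{proof}

\section{The homology of big mapping class groups}\label{sec-big}

In this last section we apply Lemma \ref{lem-ran} to arbitrary Cantor sets. Let $\CC$ be a Cantor set in the interior $M$ of $\Sigma$, and let $\Homeo(\Sigma,\CC)$ be its setwise stabilizer in $\Homeo(\Sigma)$. We use four known facts.
\begin{enumerate}
\item[(a)] Any two Cantor sets in a connected surface without boundary are related by a compactly supported orientation preserving homeomorphism \cite[Chapter 13]{Mo77}.
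\item[(b)] The group $\Homeo(\Sigma,\CC)\cong\Homeo(\Sigma\setminus\CC)$ has weakly contractible components \cite{Ya00}. Hence $B\Homeo(\Sigma,\CC)\simeq B\Map(\Sigma\setminus\CC)$.
\item[(c)] Let $g_t$, $t\in\Delta^n$, be a continuous family of homeomorphisms of $\Sigma$ with $g_{t_0}=\id$. Let $K$ be compact and $U\subset M$ open, with $g_t(K)\subset U$ for all $t$. Then there is a continuous family $g'_t$ of homeomorphisms, supported in a common compact subset of $U$, with $g'_{t_0}=\id$ and $g'_t|_K=g_t|_K$. This is the isotopy extension theorem \cite{EK71}, \cite[\S6]{Si72}.
\item[(d)] The group $\Map(D\setminus\CC)$ is acyclic \cite[Theorem B]{PW24}.
\end{enumerate}

\begin{thm}\label{thm-big}
The map $B\Map(\Sigma\setminus\CC)\simeq B\Homeo(\Sigma,\CC)\to B\Homeo(\Sigma)$ is acyclic. In particular, $\Map(S^2\setminus\CC)$ has the integral homology of $BSO(3)$. If $\Sigma$ is neither the sphere nor the torus, then $\Map(\Sigma\setminus\CC)\to\Map(\Sigma)$ is an isomorphism on homology for all coefficient modules.
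\end{thm}

\begin{proof}
For an open disk $V$, let $Z(V)$ be the simplicial set whose $n$-simplices are the families of subsets $(g_t(K))_{t\in\Delta^n}$. Here $K\subset V$ is a Cantor set, and $g_t$ is a continuous family of homeomorphisms of $V$ with common compact support. Exhaust $V$ by closed disks $D_1\subset D_2\subset\cdots$, and fix a Cantor set $K$ in the interior of $D_1$. By (a), $Z(V)$ is the increasing union of the quotients
\[\Sing\Homeo(D_k)/\Sing\Homeo(D_k,K).\]
The group $\Homeo(D_k)$ is contractible by the Alexander trick. So by (b), each quotient is a classifying space for $\Map(D_k\setminus K)$. By (d), $Z(V)$ is acyclic.

Write $Q=\Homeo(\Sigma)$ and $Q'=\Homeo(\Sigma,\CC)$. The homotopy fiber of the map in the statement is $\Sing Q/\Sing Q'$. For $U\in\CD(M)$, let $Q_U$ be the set of $g\in Q$ such that $g(\CC)$ fills $U$. It is open and invariant under right multiplication by $Q'$. By Theorem \ref{thm-svk} and Remark \ref{rem-fill}, $\hocolim\Sing Q_U\to\Sing Q$ is a weak equivalence. Dividing by the free action of $\Sing Q'$ gives
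\[\hocolim_{U\in\CD(M)}\big(\Sing Q_U/\Sing Q'\big)\simeq\Sing Q/\Sing Q'.\]
A simplex of $\Sing Q_U/\Sing Q'$ is a family of subsets $g_t(\CC)$ that fill $U$. By (c), applied to $g_tg_{t_0}^{-1}$, such a family is a simplex of $\prod_{V\in\pi_0U}Z(V)$. Conversely, every simplex of this product has that form, by (a) and extension by the identity. So every term of the homotopy colimit is acyclic. The homotopy colimit therefore has the homology of $\CD(M)$, which is contractible by Lemma \ref{lem-ran}.
\end{proof}

\begin{cor}\label{cor-big}
The inclusions of $\CB V_{d,r}(\Sigma)$ and $\CH V_{d,r}(\Sigma)$ in $\Map(\Sigma\setminus\CC)$ induce isomorphisms on homology with coefficients in $\BZ[\frac1{d-1}]$. For $d=2$ they induce isomorphisms on integral homology.
\end{cor}

\begin{proof}
Let $\CT$ be the action groupoid of $\Homeo(\Sigma)$ on the discrete set of Cantor sets in $M$. By (a) and (b), $B\CT\simeq B\Map(\Sigma\setminus\CC)$. The assignment $c\mapsto\CC(c)$ defines functors to $\CT$ from the groupoids $\CT_p$ in the proof of Theorem \ref{thm-model}, compatibly with the simplicial operators. We get a commutative square
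\[
\begin{array}{ccc}
|B\CT_\bullet|&\longrightarrow&B\CT\\
\downarrow&&\downarrow\\
B\Diff(\Sigma)&\longrightarrow&B\Homeo(\Sigma)
\end{array}
\]
whose top map is a model for the inclusion of $G_r$. The bottom map is a weak equivalence. The vertical maps are isomorphisms on homology with coefficients in $\BZ[\frac1{d-1}]$, by Corollary \ref{cor-surface} and Theorem \ref{thm-big}. Hence so is the top map.
\end{proof}

\end{document}
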